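\documentclass[12pt,a4paper]{amsproc}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{coro}[teor]{Corollary}
\newtheorem{defi}[teor]{Definition}
\newtheorem{problem}[teor]{Problem}
\newtheorem{question}[teor]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}

\title{An oscillation stability dichotomy for Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use asymptotic games, which also appear in the tight--minimal dichotomies of Ferenczi--Rosendal and of C\'aceres-Rigo--Ferenczi, to determine which separable Banach spaces are oscillation stable. We prove that every Lipschitz function on the unit sphere of a separable space $X$ is almost constant on the sphere of an almost isometric copy of $X$ if, and only if, $X$ embeds almost isometrically into $c_0$. Thus Gowers' theorem on $c_0$ accounts for all the separable examples. In particular, the Gurarij space and $C[0,1]$ are not oscillation stable. On each of them we exhibit a $1$-Lipschitz function which oscillates by at least $1/2$ on every isomorphic copy of the space.
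\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

All Banach spaces below are real. Unless we say otherwise they are separable and infinite dimensional, and so are their subspaces, which we take to be closed.

A Lipschitz function on the unit sphere of a Banach space is almost constant on the spheres of finite dimensional subspaces of arbitrarily large dimension \cite{Mi}. Two theorems describe what survives in infinite dimension. W. T. Gowers \cite{Go} proved that on $c_0$ one can always find an infinite dimensional subspace of this kind. E. Odell and Th. Schlumprecht \cite{OS} proved that this fails for $\ell_p$, $1\leq p<\infty$. They also showed that if every Lipschitz function can be stabilized inside every subspace of $X$, then every subspace of $X$ contains $c_0$. We refer to \cite{DLT} for a survey.

Ramsey theory usually asks for more than some infinite substructure. It asks for a monochromatic copy of the structure one started with. This is the form of oscillation stability considered for homogeneous metric structures by A. Kechris, V. Pestov and S. Todorcevic \cite{KPT}. To state it for Banach spaces, call a linear map $T$ an \emph{$\eps$-embedding} if $\|x\|\leq\|Tx\|\leq(1+\eps)\|x\|$ for all $x$, and call its range an \emph{$\eps$-copy} of its domain. We write $\osc(f,A)=\sup_A f-\inf_A f$.

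\begin{defi}\label{def:stable}
A Banach space $X$ is \emph{oscillation stable} if for every Lipschitz function $f:S_X\to\R$ and every $\eps>0$ there is an $\eps$-copy $Y\subseteq X$ of $X$ such that $\osc(f,S_Y)\leq\eps$.
\end{defi}

One often requires $Y$ to be isometric to $X$. Allowing $\eps$-copies weakens the property, so our negative results apply to both versions.

The space $c_0$ is oscillation stable and the spaces $\ell_p$, $1\leq p<\infty$, are not. The theorems above leave the general case undecided. For instance, if $X$ contains $c_0$ then every Lipschitz function stabilizes on some subspace, and the whole question is whether this subspace can be a copy of $X$. Several results point towards a positive answer for universal spaces.
\begin{itemize}
\item The Urysohn sphere is oscillation stable as a metric space, by work of J. Lopez-Abad, L. Nguyen Van Th\'e and N. Sauer \cite{LN,NS}.
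\item Every renorming of $C[0,1]$ contains almost isometric copies of $C[0,1]$, by a theorem of J. Lindenstrauss and A. Pe\l czy\'nski \cite{LP}.
\item Every weak* Borel, uniformly continuous function on the sphere of the nonseparable space $\ell_\infty$ is almost constant on an isometric copy of $\ell_\infty$. This was proved by T. Bice, N. de Rancourt, J. Hubi\v{c}ka and M. Kone\v{c}n\'y \cite{BRHK}.
\end{itemize}
The natural test case is the Gurarij space $\mathbb G$ \cite{Gu,KS}, which is the linear counterpart of the Urysohn space. To our knowledge neither this case nor the general problem had been settled.

\begin{problem}
Which separable Banach spaces are oscillation stable? Is the Gurarij space one of them?
\end{problem}

We give a complete answer. Say that $X$ \emph{embeds almost isometrically} into $V$ if there is an $\eps$-embedding of $X$ into $V$ for every $\eps>0$.

\begin{teor}\label{main}
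A separable Banach space $X$ is oscillation stable if, and only if, it embeds almost isometrically into $c_0$. That is, exactly one of the following holds:
\begin{itemize}
\item[(1)] $X$ embeds almost isometrically into $c_0$.
\item[(2)] There are a Lipschitz function $f:S_X\to\R$ and $\delta>0$ such that $\osc(f,S_Y)>\delta$ for every $\delta$-copy $Y\subseteq X$ of $X$.
\end{itemize}
\end{teor}

So oscillation stability, which only mentions copies of $X$, forces $X$ to be minimal: it embeds almost isometrically into each of its subspaces. For universal spaces the function in (2) can be written down, and it works for isomorphic copies as well.

\begin{teor}\label{universal}
On the sphere of every separable Banach space there is a $1$-Lipschitz function $f$ such that $\osc(f,S_Y)\geq 1/2$ for every subspace $Y$ containing isomorphic copies of both $c_0$ and $\ell_1$. In particular, $\mathbb G$ and $C[0,1]$ are not oscillation stable, even with respect to isomorphic copies.
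\end{teor}

\subsection{A sketch of the proof}

Asymptotic games also appear in the tight--minimal dichotomy of V. Ferenczi and Ch. Rosendal \cite{FR}, and in its extension to other kinds of embeddings by A. C. C\'aceres-Rigo and V. Ferenczi \cite{CF}. In those papers an embedding is tested by an asymptotic game, in which player I imposes gaps and player II builds vectors beyond them. A strategy for I yields a sequence of intervals governing the whole space, while a strategy for II is transported into subspaces to produce minimality. The two players have loosely similar roles below, for almost isometric embeddings of $X$ into itself.

In Section \ref{sec:games} we consider a short asymptotic game, whose value $N(a,b)$ is the largest norm that II can reach by adding a vector of norm $a$ and a far away vector of norm $b$. A strategy for I gives an upper estimate by $N$. A strategy for II can be played inside any copy of $X$, where it produces a unit vector with a gap separating a head of size $a$ from a tail of size $b$. The main observation is that having such a gap \emph{somewhere} is measured by a Lipschitz function. If $X$ is oscillation stable, there is therefore a copy of $X$ in which \emph{every} unit vector has gaps of all the possible types. Since heads increase and tails decrease as the gap moves, this gives a lower estimate by $N$ at every position (Section \ref{sec:split}). The comparison of these two monotone quantities is in the spirit of Sierpi\'nski's colouring by two orders.

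In Section \ref{sec:value} we deduce from the two estimates that $N$ is associative. By the argument of Bohnenblust \cite{Bo}, it is the $\ell_p$-norm for some $1\leq p\leq\infty$. In Section \ref{sec:sums} we embed $X$ into $c_0$ if $p=\infty$, and into an $\ell_p$-sum of finite dimensional spaces if $p<\infty$. For $p>1$ we use a theorem of N. Kalton and D. Werner \cite{KW}. For $p=1$ that theorem does not apply, and we construct the embedding from a sequence of gaps lying in a sequence of different copies of $X$. Finally, in Section \ref{sec:dichotomy}, the theorem of Odell and Schlumprecht rules out $p<\infty$.

\section{Preliminaries}\label{sec:prelim}

We write $S_X$ and $B_X$ for the unit sphere and the closed unit ball of $X$, and $\cof(X)$ for the set of its closed finite codimensional subspaces.

For the space $X$ under study we fix finite dimensional subspaces
$$\{0\}=X_0\subseteq X_1\subseteq\dots\subseteq X,\qquad \{0\}=F_0\subseteq F_1\subseteq\dots\subseteq X^*,$$
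such that $\bigcup_nX_n$ is dense in $X$ and $\sup_n\sup_{\varphi\in B_{F_n}}\varphi(z)=\|z\|$ for all $z\in X$. They exist by separability.

\begin{defi}
The $n$-th \emph{head} and the $n$-th \emph{tail} of $z\in X$ are
$$h_n(z)=\sup_{\varphi\in B_{F_n}}\varphi(z),\qquad t_n(z)=\dist(z,X_n).$$
\end{defi}

Both are seminorms dominated by the norm, and $\ker h_n\in\cof(X)$. As $n\to\infty$, $h_n(z)$ increases to $\|z\|$ and $t_n(z)$ decreases to $0$. By Dini's theorem both limits are uniform on the unit ball of each finite dimensional subspace.

We shall use two classical facts. The first is James' theorem \cite{Ja}: a space containing $c_0$, respectively $\ell_1$, isomorphically contains $\eps$-copies of it for every $\eps>0$. The second is due to Krein, Krasnoselskii and Milman.

\begin{lemma}[Lemma 2.c.8 in \cite{LT}]\label{kkm}
Let $E\subseteq X$ be finite dimensional and let $W\subseteq X$ be an infinite dimensional subspace. Then there is $y\in W$ with $\|y\|=\dist(y,E)=1$.
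\end{lemma}

\subsection{Ramsey-like theorems and an embedding theorem}

\begin{teor}[Gowers \cite{Go}]\label{gowers}
For every Lipschitz function $f:S_{c_0}\to\R$ and every $\eps>0$ there is a subspace $W$ of $c_0$ with $\osc(f,S_W)\leq\eps$.
\end{teor}

\begin{teor}[Odell--Schlumprecht \cite{OS}]\label{os}
There are sets $A,B\subseteq S_{\ell_1}$ with $\dist(A,B)\geq1$ and with the following property. If $(w_i)_i$ is a sequence of successive, finitely supported unit vectors of $\ell_1$ with non-negative coordinates, then the convex hull of $\{w_i\}_i$ is at distance $0$ from $A$ and at distance $0$ from $B$.
\end{teor}

Here $A$ and $B$ are two of the sets $B_k$ of \cite{OS}, with distant indices. The construction is also explained in \cite{Ma}.

For $a,b\geq 0$ put $N_p(a,b)=(a^p+b^p)^{1/p}$ if $1\leq p<\infty$, and $N_\infty(a,b)=\max\{a,b\}$. A space $X$ has \emph{property $(m_p)$} if
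$$\limsup_k\|x+y_k\|=N_p\big(\|x\|,\limsup_k\|y_k\|\big)$$
for every $x\in X$ and every weakly null sequence $(y_k)_k$ in $X$.

\begin{teor}[Kalton--Werner, Section 3 of \cite{KW}]\label{kw}
Let $1<p\leq\infty$ and let $X$ be a separable space with property $(m_p)$ which does not contain $\ell_1$. If $p=\infty$, then $X$ embeds almost isometrically into $c_0$. If $p<\infty$, then $X$ is isomorphic to a subspace of an $\ell_p$-sum of finite dimensional spaces.
\end{teor}

\section{Games for gaps}\label{sec:games}

In this section $X$ is an arbitrary separable space.

\begin{defi}
Let $a,b\geq0$. In the game $G_X(a,b)$, player II plays $x\in X$ with $\|x\|\leq a$, player I plays $Z\in\cof(X)$, and player II plays $y\in Z$ with $\|y\|\leq b$. Diagrammatically,
\begin{center}
\begin{tabular}{cccc}
\textbf{I} & & $Z$ & \\
\textbf{II} & $x$ & & $y\in Z$
\end{tabular}
\end{center}
Player II tries to make $\|x+y\|$ large, and player I tries to make it small. The \emph{value} of the game is
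$$N(a,b)=\sup_{\|x\|\leq a}\ \inf_{Z\in\cof(X)}\ \sup_{y\in Z,\ \|y\|\leq b}\|x+y\|.$$
\end{defi}

This is an asymptotic game in the sense of \cite{MMT}, and $N$ is a homogeneous form of one of Milman's asymptotic moduli \cite{Mi}.

\begin{lemma}\label{basic}
The function $N$ is positively homogeneous and non-decreasing in each variable. For all $a,b,s,t\geq0$,
$$\max\{a,b\}\leq N(a,b)\leq a+b,\qquad N(a+s,b+t)\leq N(a,b)+s+t.$$
In particular, $|N(a,b)-N(a',b')|\leq|a-a'|+|b-b'|$.
\end{lemma}

\begin{proof}
Homogeneity, monotonicity and the bound $a+b$ are clear. Player II secures $a$ by playing $y=0$, and secures $b$ by playing $x=0$. For the last inequality, a vector of norm at most $a+s$ is within $s$ of a multiple of itself of norm at most $a$, and the same holds for $b+t$ inside any $Z$.
\end{proof}

We first make the strategies of player I uniform on finite dimensional spaces.

\begin{lemma}\label{playerI}
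For every finite dimensional $E\subseteq X$ and every $\eps>0$ there is $Z\in\cof(X)$ such that
$$\|x+y\|\leq N(\|x\|,\|y\|)+\eps(\|x\|+\|y\|)\qquad(x\in E,\ y\in Z).$$
Consequently, $\limsup_k\|x+y_k\|\leq N(\|x\|,\limsup_k\|y_k\|)$ for every $x\in X$ and every weakly null sequence $(y_k)_k$.
\end{lemma}

\begin{proof}
The set $\{(x,b)\in E\times[0,1]:\|x\|+b=1\}$ is compact for the metric $\|x-x'\|+|b-b'|$. Let $(x_i,b_i)_i$ be a finite $\eps/3$-net in it. For each $i$, player I has an answer $Z_i$ to $x_i$ such that
$$\|x_i+y\|\leq N(\|x_i\|,b_i)+\eps/3\qquad(y\in Z_i,\ \|y\|\leq b_i).$$
Put $Z=\bigcap_iZ_i$, and let $x\in E$, $y\in Z$. By homogeneity we may assume $\|x\|+\|y\|=1$. Choose $(x_i,b_i)$ within $\eps/3$ of $(x,\|y\|)$. There is a multiple $y'$ of $y$ with $\|y'\|\leq b_i$ and $\|y-y'\|\leq|\,\|y\|-b_i|$. Then
$$\|x+y\|\leq\|x_i+y'\|+\eps/3\leq N(\|x_i\|,b_i)+2\eps/3\leq N(\|x\|,\|y\|)+\eps.$$
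The last assertion follows because $\dist(y_k,Z)\to0$ for every $Z\in\cof(X)$.
\end{proof}

We now turn to player II. The next function is small at $z$ when $z$ has a gap, at some position, with a part of norm at most $a$ before it and a part of norm at most $b$ after it.

\begin{defi}
For $a,b\geq0$, the \emph{gap function} $g_{a,b}:X\to[0,\infty)$ is
$$g_{a,b}(z)=\inf_{m\geq0}\ \inf_{u\in X_m}\ \max\big\{\|u\|-a,\ \|z-u\|-b,\ h_m(z-u)\big\}.$$
\end{defi}

Being an infimum of $1$-Lipschitz functions of $z$, the function $g_{a,b}$ is $1$-Lipschitz.

\begin{lemma}\label{playerII}
Suppose that $N(a,b)=1$. Then $\inf_{S_Y}g_{a,b}\leq\eps$ for every $\eps$-copy $Y\subseteq X$ of $X$.
\end{lemma}

\begin{proof}
Let $T:X\to X$ be an $\eps$-embedding with range $Y$, and let $0<\eta<1$. Player II has a strategy in $G_X(a,b)$ which secures $\|x+y\|>1-\eta$. Let $x$ be its first move, and choose $m$ and $u\in X_m$ with $\|Tx-u\|<\eta$. Let I play $Z=T^{-1}(\ker h_m)$, and let $y$ be the answer of the strategy.

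Put $\rho=\|Tx+Ty\|>1-\eta$, $z=(Tx+Ty)/\rho\in S_Y$ and $u'=u/\rho\in X_m$. Then
$$\|u'\|\leq\frac{(1+\eps)a+\eta}{1-\eta},\qquad\|z-u'\|\leq\frac{(1+\eps)b+\eta}{1-\eta},\qquad h_m(z-u')\leq\frac{\eta}{1-\eta}.$$
Since $a,b\leq N(a,b)=1$, the conclusion follows as $\eta\to0$.
\end{proof}

\section{Split copies}\label{sec:split}

In this section and in the next two, $X$ is assumed to be oscillation stable.

\begin{lemma}\label{finite}
If $f_1,\dots,f_k$ are Lipschitz functions on $S_X$ and $\eps>0$, there is an $\eps$-copy $Y\subseteq X$ of $X$ with $\osc(f_i,S_Y)\leq\eps$ for all $i\leq k$.
\end{lemma}

\begin{proof}
Choose $0<\eta\leq\eps$ with $(1+\eta)^k\leq1+\eps$. Suppose that $\eta$-embeddings $T_1,\dots,T_{i-1}$ of $X$ into itself have been chosen, and let $R=T_1\cdots T_{i-1}$ (the identity if $i=1$). The function $x\mapsto f_i(Rx/\|Rx\|)$ is Lipschitz on $S_X$. Hence there is an $\eta$-embedding $T_i$ such that $f_i$ oscillates by at most $\eta$ on the sphere of $RT_iX$. Take $Y=T_1\cdots T_kX$.
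\end{proof}

\begin{defi}
An $\eps$-copy $Y\subseteq X$ of $X$ is \emph{$\eps$-split} if for every $z\in Y$ and every $n$ there is $u\in X_n$ such that
\begin{equation}\label{eq:split}
N\big(\max\{\|u\|,h_n(z)\},\ \|z-u\|\big)\leq(1+\eps)\|z\|.
\end{equation}
\end{defi}

By monotonicity of $N$, an $\eps$-split copy $Y$ satisfies
\begin{equation}\label{eq:profile}
N\big(h_n(z),t_n(z)\big)\leq(1+\eps)\|z\|\qquad(z\in Y,\ n\geq0).
\end{equation}
Note that the position $n$ is now prescribed, whereas the gap functions only see some position depending on $z$.

\begin{prop}\label{split}
For every $\eps>0$ there is an $\eps$-split copy of $X$.
\end{prop}

\begin{proof}
Choose an integer $k\geq4/\eps$, and put $\delta=1/k$ and $a_i=i\delta$ for $0\leq i\leq k$. Since $N(a_i,0)=a_i\leq1\leq N(a_i,1)$, there is $b_i\in[0,1]$ with $N(a_i,b_i)=1$. By Lemma \ref{finite} there is a $\delta/3$-copy $Y$ on whose sphere each $g_{a_i,b_i}$ oscillates by at most $\delta/3$. By Lemma \ref{playerII},
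\begin{equation}\label{eq:allgaps}
g_{a_i,b_i}(z)<\delta\qquad(z\in S_Y,\ 0\leq i\leq k).
\end{equation}

It is enough to check \eqref{eq:split} for $z\in S_Y$. Fix $n$. If $h_n(z)<2\delta$ we take $u=0$, since $N(h_n(z),1)\leq1+2\delta$. Otherwise choose $i$ with
$$a_i+2\delta\leq h_n(z)<a_i+3\delta.$$
By \eqref{eq:allgaps} there are $m$ and $u\in X_m$ with
$$\|u\|<a_i+\delta,\qquad\|z-u\|<b_i+\delta,\qquad h_m(z-u)<\delta.$$
Then $h_m(z)<a_i+2\delta\leq h_n(z)$. Heads increase with the index, so $m<n$ and $u\in X_n$. The left side of \eqref{eq:split} is at most $N(a_i+3\delta,b_i+\delta)\leq1+4\delta\leq1+\eps$.
\end{proof}

We obtain a lower estimate which complements Lemma \ref{playerI}.

\begin{lemma}\label{lower}
Let $Y$ be an $\eps$-split copy and let $E\subseteq Y$ be finite dimensional. There is $n$ such that
$$N(\|x\|,t_n(y))\leq\|x+y\|+3\eps(\|x\|+\|y\|)\qquad(x\in E,\ y\in Y\cap\ker h_n).$$
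\end{lemma}

\begin{proof}
Choose $n$ with $h_n(x)\geq(1-\eps)\|x\|$ and $t_n(x)\leq\eps\|x\|$ for all $x\in E$. If $h_n(y)=0$, then $\|x\|\leq h_n(x+y)+\eps\|x\|$ and $t_n(y)\leq t_n(x+y)+\eps\|x\|$. By Lemma \ref{basic} and \eqref{eq:profile},
$$N(\|x\|,t_n(y))\leq(1+\eps)\|x+y\|+2\eps\|x\|.\qedhere$$
\end{proof}

\section{The value of the game}\label{sec:value}

The lower estimate involves $t_n(y)$, which may be smaller than $\|y\|$. Lemma \ref{kkm} supplies vectors for which nothing is lost.

\begin{lemma}\label{exact}
Let $E\subseteq X$ be finite dimensional and let $\eps>0$. Every subspace $W$ of $X$ contains a unit vector $y$ such that
$$\big|\,\|x+sy\|-N(\|x\|,|s|)\,\big|\leq\eps(\|x\|+|s|)\qquad(x\in E,\ s\in\R).$$
\end{lemma}

\begin{proof}
Let $\delta=\min\{1,\eps/7\}$, and let $T$ be a $\delta$-embedding whose range is $\delta$-split. Let $Z$ be given by Lemma \ref{playerI} for $E$ and $\eps$, and let $n$ be given by Lemma \ref{lower} for $TE$. Apply Lemma \ref{kkm} to $X_n$ and to the subspace $T(W\cap Z)\cap\ker h_n$. After rescaling we get a unit vector $y\in W\cap Z$ with $h_n(Ty)=0$ and $t_n(Ty)=\|Ty\|\geq1$.

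The upper bound for $\|x+sy\|$ holds because $y\in Z$. For the lower bound,
\begin{align*}
N(\|x\|,|s|)&\leq N\big(\|Tx\|,t_n(sTy)\big)\\
&\leq\|T(x+sy)\|+3\delta(\|Tx\|+\|sTy\|)\\
&\leq\|x+sy\|+7\delta(\|x\|+|s|).\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{assoc}
For all $a,b,c\geq0$ we have $N(N(a,b),c)=N(a,N(b,c))$.
\end{prop}

\begin{proof}
We may assume $a+b+c\leq1$. Fix $\delta>0$. We write $\alpha\approx\beta$ when $|\alpha-\beta|$ is at most an absolute constant times $\delta$.

Let $Y$ be a $\delta$-split copy and let $x\in S_Y$. Let $Z$ and $n$ be given by Lemmas \ref{playerI} and \ref{lower} for $E=\R x$ and $\delta$, and put $W=Y\cap Z\cap\ker h_n$. For $w\in W$ with $\|w\|\leq b+c$ we have
\begin{equation}\label{eq:sandwich}
N(a,t_n(w))-3\delta\leq\|ax+w\|\leq N(a,\|w\|)+\delta.
\end{equation}
By Lemma \ref{kkm} choose $y_1\in W$ with $\|y_1\|=t_n(y_1)=1$. Then \eqref{eq:sandwich} gives $\|ax+by_1\|\approx N(a,b)$. Next choose a unit vector $y_2\in W$ as in Lemma \ref{exact}, for $\delta$ and the space $X_n+\R x+\R y_1$. Put $w=by_1+cy_2$. By the choice of $y_2$,
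\begin{equation}\label{eq:left}
\|ax+w\|\approx N(N(a,b),c),\qquad\|w\|\approx N(b,c).
\end{equation}

Let $u\in X_n$ be a nearest point to $w$, so that $\|u\|\leq2\|w\|\leq2$. Since $\|by_1-u\|\geq b\,t_n(y_1)=b$, the choice of $y_2$ also gives
$$t_n(w)=\|(by_1-u)+cy_2\|\geq N(\|by_1-u\|,c)-3\delta\geq N(b,c)-3\delta.$$
Thus $t_n(w)\approx\|w\|\approx N(b,c)$, and \eqref{eq:sandwich} yields $\|ax+w\|\approx N(a,N(b,c))$. Compare with \eqref{eq:left} and let $\delta\to0$.
\end{proof}

The next step is Bohnenblust's argument \cite{Bo}. We include it because we do not know in advance that $N$ is symmetric.

\begin{coro}\label{value}
There is $1\leq p\leq\infty$ such that $N=N_p$.
\end{coro}

\begin{proof}
Put $\lambda_1=1$ and $\lambda_{k+1}=N(\lambda_k,1)$. Associativity gives $\lambda_{k+l}=N(\lambda_k,\lambda_l)$. With homogeneity, induction on $l$ then gives $\lambda_{kl}=\lambda_k\lambda_l$. The sequence $(\lambda_k)_k$ is non-decreasing, so comparing $k^r$ with powers of $2$ shows that $\lambda_k=k^\alpha$, where $\alpha=\log_2\lambda_2\in[0,1]$.

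If $\alpha=0$, then $N(1,1)=1$, so $N(a,b)\leq\max\{a,b\}$ and $N=N_\infty$. If $\alpha>0$, put $p=1/\alpha$. Then $N(k^{1/p},l^{1/p})=(k+l)^{1/p}$ for all positive integers $k,l$. By homogeneity and continuity, $N=N_p$.
\end{proof}

\section{Embeddings into sums of finite dimensional spaces}\label{sec:sums}

\subsection{The case \texorpdfstring{$p>1$}{p>1}}

\begin{prop}\label{pbig}
If $N=N_p$ with $1<p\leq\infty$, then $X$ does not contain $\ell_1$ and has property $(m_p)$.
\end{prop}

\begin{proof}
Suppose that $X$ contains $\ell_1$. For each $\eps>0$ there is an $\eps$-embedding $V:\ell_1\to X$. Every $Z\in\cof(X)$ contains a vector $Va$ with $a\in[e_i]_{i\geq2}$ and $\|a\|_1=1$, and $\|Ve_1+Va\|\geq2$. Hence $N(1+\eps,1+\eps)\geq2$ for every $\eps$, which contradicts $p>1$.

Next we show that, for every $n$ and every weakly null sequence $(v_k)_k$ in $X$,
\begin{equation}\label{eq:radius}
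\|v_k\|-t_n(v_k)\to0.
\end{equation}
Otherwise, pass to a subsequence along which the nearest points in $X_n$ converge. We obtain $u\in X_n$ and $\beta>0$ with $\|v_k\|\to\beta$ and $\lim_k\|v_k-u\|<\beta$. For $s>0$ we have $(1+s)v_k=s(v_k-u)+(v_k+su)$, so Lemma \ref{playerI} gives
$$(1+s)\beta\leq s\lim_k\|v_k-u\|+N_p(s\|u\|,\beta).$$
Since $p>1$, the last term is $\beta+o(s)$ as $s\to0$. Therefore $\beta\leq\lim_k\|v_k-u\|$, a contradiction.

Now let $x\in X$ and let $(y_k)_k$ be weakly null, with $b=\limsup_k\|y_k\|$. The inequality $\leq$ in $(m_p)$ is Lemma \ref{playerI}. For the other one, pass to a subsequence with $\|y_k\|\to b$. Let $T$ be a $\delta$-embedding with $\delta$-split range, and choose $n$ with $h_n(Tx)\geq\|x\|-\delta$ and $t_n(Tx)\leq\delta$. Put $z_k=T(x+y_k)$. The sequence $(Ty_k)_k$ is weakly null, so $h_n(Ty_k)\to0$ and \eqref{eq:radius} applies to it. Hence
$$\liminf_kh_n(z_k)\geq\|x\|-\delta,\qquad\liminf_kt_n(z_k)\geq b-\delta.$$
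By \eqref{eq:profile}, $N_p(\|x\|,b)\leq(1+\delta)^2\liminf_k\|x+y_k\|+2\delta$. Let $\delta\to0$.
\end{proof}

\subsection{The case \texorpdfstring{$p=1$}{p=1}}

We would like to cut a vector at infinitely many positions $n_1<n_2<\dots$. A single split copy does not allow this, for two reasons: the remainder $z-u$ need not lie in the copy, and the errors would not be summable. We therefore move the remainder into a new and better copy before each cut.

\begin{prop}\label{pone}
If $N=N_1$, then $X$ is isomorphic to a subspace of an $\ell_1$-sum of finite dimensional spaces.
\end{prop}

\begin{proof}
We divide the proof into three steps.

\medskip\noindent\textit{Step 1: the seminorms.}
For $j\geq1$ let $\eps_j=2^{-j-2}$, so that $\prod_j(1+\eps_j)^2\leq2$. Let $T_j:X\to X$ be an $\eps_j$-embedding with $\eps_j$-split range. Put $R_0=\mathrm{Id}$ and $R_j=T_jR_{j-1}$.

Starting from $D_0=\{0\}$ and $n_0=0$, define the finite dimensional space
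$$D_j=R_jX_j+T_j(D_{j-1}+X_{n_{j-1}}),$$
and choose $n_j>n_{j-1}$ such that $h_{n_j}(x)\geq\|x\|/2$ for all $x\in D_j$. Write $K_j=2B_{F_{n_j}}$. The restrictions to $D_j$ of the elements of $K_j$ form a compact convex subset of $D_j^*$ whose support function $2h_{n_j}$ dominates the norm. So this set contains $B_{D_j^*}$, that is,
\begin{equation}\label{eq:lift}
\text{every }\varphi\in B_{X^*}\text{ agrees on }D_j\text{ with some }\chi\in K_j.
\end{equation}
Let $\Lambda_j$ be the set of pairs $(\chi',\chi)\in K_{j-1}\times K_j$ such that $\chi\circ T_j=\chi'$ on $D_{j-1}$, and put
$$q_j(z)=\sup\big\{|\chi(R_jz)-\chi'(R_{j-1}z)|:(\chi',\chi)\in\Lambda_j\big\}.$$
Each $q_j$ is a seminorm whose kernel has finite codimension. We shall prove that
\begin{equation}\label{eq:l1}
\|z\|\leq\sum_{j\geq1}q_j(z)\leq16\|z\|\qquad(z\in X).
\end{equation}
This embeds $X$ into the $\ell_1$-sum of the spaces $(X/\ker q_j,\,q_j)$.

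\medskip\noindent\textit{Step 2: the upper estimate.}
Put $z_1=z$. Given $z_j$, apply \eqref{eq:split} to the vector $T_jz_j$ and the position $n_j$. We obtain $u_j\in X_{n_j}$ such that, with
$$z_{j+1}=T_jz_j-u_j,\qquad\alpha_j=\max\{\|u_j\|,h_{n_j}(T_jz_j)\},$$
we have $\alpha_j+\|z_{j+1}\|\leq(1+\eps_j)^2\|z_j\|$. Dividing by $\prod_{i\leq j}(1+\eps_i)^2$ and summing over $j$ gives $\sum_j\alpha_j\leq2\|z\|$.

We have $R_jz-T_jz_j\in D_j$ for all $j\geq1$. Indeed, this vector is $0$ for $j=1$, and
$$R_{j+1}z-T_{j+1}z_{j+1}=T_{j+1}\big((R_jz-T_jz_j)+u_j\big).$$
Let $j\geq2$ and $(\chi',\chi)\in\Lambda_j$. The functional $\chi\circ T_j-\chi'$ vanishes on $D_{j-1}$, and $T_{j-1}z_{j-1}=z_j+u_{j-1}$. Therefore
\begin{align*}
\chi(R_jz)-\chi'(R_{j-1}z)&=(\chi\circ T_j-\chi')(R_{j-1}z)\\
&=(\chi\circ T_j-\chi')(T_{j-1}z_{j-1})\\
&=\chi(T_jz_j)+\chi(T_ju_{j-1})-\chi'(T_{j-1}z_{j-1}).
\end{align*}
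The absolute values of the three terms are at most $2\alpha_j$, $4\alpha_{j-1}$ and $2\alpha_{j-1}$. So $q_j(z)\leq2\alpha_j+6\alpha_{j-1}$. Also $q_1(z)\leq2\alpha_1$, because $K_0=\{0\}$. Hence $\sum_jq_j(z)\leq8\sum_j\alpha_j\leq16\|z\|$.

\medskip\noindent\textit{Step 3: the lower estimate.}
By Step 2 and density, we may assume that $z\in X_k$ for some $k\geq1$. Choose $\varphi_0\in B_{X^*}$ with $\varphi_0(z)=\|z\|$. Since $\|T_jx\|\geq\|x\|$ for all $x$, the Hahn--Banach theorem gives inductively $\varphi_j\in B_{X^*}$ with $\varphi_j\circ T_j=\varphi_{j-1}$. Put $\chi_0=0$, and for $j\geq1$ use \eqref{eq:lift} to choose $\chi_j\in K_j$ agreeing with $\varphi_j$ on $D_j$.

If $x\in D_{j-1}$, then $T_jx\in D_j$, so
$$\chi_j(T_jx)=\varphi_j(T_jx)=\varphi_{j-1}(x)=\chi_{j-1}(x).$$
Thus $(\chi_{j-1},\chi_j)\in\Lambda_j$. As $R_kz\in D_k$, we conclude that
$$\sum_{j=1}^kq_j(z)\geq\sum_{j=1}^k\big(\chi_j(R_jz)-\chi_{j-1}(R_{j-1}z)\big)=\chi_k(R_kz)=\varphi_k(R_kz)=\|z\|.$$
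This proves \eqref{eq:l1}.
\end{proof}

\section{The dichotomy}\label{sec:dichotomy}

We no longer assume that $X$ is oscillation stable. The following is a direct consequence of the theorem of Odell and Schlumprecht.

\begin{prop}\label{sums}
Let $1\leq p<\infty$, and suppose that $X$ is isomorphic to a subspace of $V=(\sum_jE_j)_{\ell_p}$, where the $E_j$ are finite dimensional. Then there is a Lipschitz function $f:S_X\to\R$ with $\osc(f,S_Y)\geq1$ for every subspace $Y$ of $X$.
\end{prop}

\begin{proof}
For $v=(v_j)_j\in S_V$ put $\mu(v)=(\|v_j\|^p)_j\in S_{\ell_1}$. The inequality $|s^p-t^p|\leq p|s-t|(s^{p-1}+t^{p-1})$ and H\"older's inequality show that $\mu$ is $2p$-Lipschitz. Let $U:X\to V$ be an isomorphic embedding, let $A,B$ be as in Theorem \ref{os}, and define
$$f(z)=\dist\big(\mu(Uz/\|Uz\|),A\big).$$
This function is Lipschitz on $S_X$.

Let $Y$ be a subspace of $X$ and let $\eta>0$. By the usual gliding hump argument, there are successive, finitely supported unit vectors $w_i\in V$ such that every unit vector in their span is within $\eta$ of $S_{UY}$. The vectors $\mu(w_i)$ are successive, non-negative unit vectors of $\ell_1$. For convex coefficients $(c_i)_i$ we have
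$$\mu\Big(\sum_ic_i^{1/p}w_i\Big)=\sum_ic_i\,\mu(w_i).$$
By Theorem \ref{os}, $\inf_{S_Y}f\leq2p\eta$ and $\sup_{S_Y}f\geq1-2p\eta$. Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Condition (2) is the negation of oscillation stability, so it is enough to prove the first assertion.

Suppose that $X$ is oscillation stable. By Corollary \ref{value}, $N=N_p$ for some $1\leq p\leq\infty$. Assume that $p<\infty$. Then $X$ is isomorphic to a subspace of an $\ell_p$-sum of finite dimensional spaces. This follows from Proposition \ref{pone} if $p=1$, and from Proposition \ref{pbig} and Theorem \ref{kw} if $p>1$. By Proposition \ref{sums}, $X$ is not oscillation stable, a contradiction. So $p=\infty$, and Proposition \ref{pbig} and Theorem \ref{kw} show that $X$ embeds almost isometrically into $c_0$.

Conversely, suppose that $X$ embeds almost isometrically into $c_0$. Let $f:S_X\to\R$ be Lipschitz, let $\eps>0$, and choose $\eta>0$ with $(1+\eta)^3\leq1+\eps$. Every subspace of $c_0$ contains $c_0$, so by James' theorem there is an $\eta$-embedding $V:c_0\to X$. Apply Theorem \ref{gowers} to $x\mapsto f(Vx/\|Vx\|)$. We obtain a subspace $W$ of $c_0$ with $\osc(f,S_{VW})\leq\eps$. Now $W$ contains an $\eta$-copy of $c_0$, and $c_0$ contains an $\eta$-copy of $X$. Hence $VW$ contains an $\eps$-copy of $X$.
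\end{proof}

\subsection{Corollaries from the dichotomy}

Every subspace of $c_0$ contains $\eps$-copies of $c_0$ for all $\eps>0$. So Theorem \ref{main} immediately gives:

\begin{coro}
An oscillation stable separable space embeds almost isometrically into each of its subspaces, and any two such spaces embed almost isometrically into each other. No separable reflexive space is oscillation stable.
\end{coro}

\begin{coro}
If $K$ is an infinite compact metrizable space, then $C(K)$ is not oscillation stable. In particular the space $c$ of convergent sequences is not, although it is isomorphic to $c_0$.
\end{coro}

\begin{proof}
Property $(m_\infty)$ holds in $c_0$ and passes to spaces which embed almost isometrically into it. In $C(K)$, let $(y_k)_k$ be a sequence of disjointly supported, non-negative functions of norm one. It is weakly null and $\|1+y_k\|=2$, so $(m_\infty)$ fails.
\end{proof}

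\subsection{Universal spaces}

For these spaces the comparison of heads and tails is enough, and the rest of the proof is not needed.

\begin{proof}[Proof of Theorem \ref{universal}]
Define
$$f(z)=\inf_{m\geq0}\max\{h_m(z),t_m(z)\}.$$
This function is $1$-Lipschitz and positively homogeneous on $X$. Let $Y$ contain isomorphic copies of $c_0$ and $\ell_1$, and let $0<\eps<1$.

By James' theorem there is an $\eps$-embedding $V:c_0\to Y$. Put $x=Ve_1$ and choose $n$ with $h_n(x)\geq1-\eps$. By Lemma \ref{kkm} there is $y\in V([e_i]_{i\geq2})\cap\ker h_n$ with $\|y\|=\dist(y,X_n+\R x)=1$. Then $\|x+y\|\leq1+\eps$. For $m\geq n$ we have $h_m(x+y)\geq h_n(x)\geq1-\eps$, and for $m\leq n$ we have $t_m(x+y)\geq1$. Therefore
$$\sup_{S_Y}f\geq\frac{1-\eps}{1+\eps}.$$

There is also an $\eps$-embedding $V':\ell_1\to Y$. Put $x'=V'e_1$ and choose $n'$ with $t_{n'}(x')\leq\eps$. Choose $a\in[e_i]_{i\geq2}$ with $\|a\|_1=1$ such that $y'=V'a$ lies in $\ker h_{n'}$. Then $\|x'+y'\|\geq2$, while $h_{n'}(x'+y')\leq1+\eps$ and $t_{n'}(x'+y')\leq1+2\eps$. Therefore
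$$\inf_{S_Y}f\leq\frac{1+2\eps}{2}.$$

Letting $\eps\to0$ gives $\osc(f,S_Y)\geq1/2$. The last assertion holds because $\mathbb G$ and $C[0,1]$ contain every separable Banach space; see \cite{KS} for $\mathbb G$.
\end{proof}

The proof of Theorem \ref{main} uses almost isometric copies in an essential way. For isomorphic copies, Theorem \ref{universal} and Proposition \ref{sums} exclude large classes of spaces, but we do not know the full answer.

\begin{question}
Suppose that for every Lipschitz function $f:S_X\to\R$ and every $\eps>0$ there is a subspace $Y$ isomorphic to $X$ with $\osc(f,S_Y)\leq\eps$. Must the separable space $X$ be isomorphic to a subspace of $c_0$?
\end{question}

\end{document}
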